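# Exact conservative renormalization of maps $C^\infty$-close to the identity

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every smooth volume-preserving or symplectic diffeomorphism of the ball $\mathbb B^d$, $d\ge2$, that preserves orientation is exactly the rescaled return map, on a periodic round ball, of a map of the same kind arbitrarily $C^\infty$-close to the identity. We also treat total renormalization, where the return domain meets every orbit. The volume-preserving version of the plugin theorem of Berger, Gourmelon and Helfter holds on $\mathbb T\times M$ if and only if $M$ is not an interval.

## 1. Introduction

### Previous results

Which dynamics occur as return maps of diffeomorphisms close to the identity? The question goes back to Ruelle and Takens [RT] and Newhouse, Ruelle and Takens [NRT]. The best results known to us are the following.

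* **Exact and conservative, in low regularity.** Fayad and Saprykina [FS] realize every volume-preserving $C^{d+\varepsilon}$ map of $\mathbb B^d$ by a volume-preserving map $C^{d+\varepsilon}$-close to the identity, for $\varepsilon<(d+1)^{-4}$.
* **Approximate, in every regularity.** A dense set of maps can be realized. This is due to Turaev [T2] and, for area-preserving maps, to Gonchenko, Turaev and Shilnikov [GTS]. See [GM, §1.1] for a recent account. Berger and Turaev [BT1] realized certain area-preserving maps of positive metric entropy exactly. They note in [BT1, §1.4] that exact realization of all area-preserving dynamics is unknown.
* **Exact, in every regularity, but not conservative.** Berger, Gourmelon and Helfter [BGH] realize every orientation-preserving diffeomorphism of the ball, and prove a total version on $\mathbb T\times M$, where $\mathbb T=\mathbb R/\mathbb Z$. They pose the conservative and symplectic cases of both theorems as open problems.

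### New results

All objects are $C^\infty$ unless stated otherwise. Let $\Omega$ be either the standard volume form on $\mathbb R^d$ or, for even $d$, the standard symplectic form. *Conservative* means preserving $\Omega$. Let $\mathcal G(U)$ be the group of endpoints of conservative isotopies compactly supported in the interior of $U$. In the symplectic case, $\mathcal G(\mathbb B^d)$ consists of Hamiltonian diffeomorphisms.

**Theorem A.** *Let $d\ge2$ and $r\ge1$ be integers, and let $f:\mathbb B^d\to\mathbb R^d$ be a conservative embedding. There is $c>0$ with the following property. For every $\delta\in(0,1)$ there are $F\in\mathcal G(\mathbb B^d)$, an integer $N\ge 2$ and a radius $\varrho\ge c\,\delta^{(r+2)^2}$ such that*

1. $\|F-\mathrm{id}\|_{C^r}\le\delta$;
2. *the sets $F^k(\varrho\mathbb B^d)$, $0\le k<N$, are pairwise disjoint;*
3. $F^N(\varrho\xi)=\varrho f(\xi)$ *for all $\xi\in\mathbb B^d$.*

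Since $r$ is arbitrary, $F$ can be taken in any $C^\infty$-neighbourhood of the identity. When $f(\mathbb B^d)=\mathbb B^d$, this is the conclusion of [FS] with $d+\varepsilon$ replaced by $\infty$.

Next let $M$ be a compact connected manifold of positive dimension, possibly with boundary, with a smooth positive probability measure $\mu$. Give $V=\mathbb T\times M$ the product volume, and define $\mathcal G(V)$ using this volume. For $0<\sigma\le\frac12$ put
$$R_\sigma(\theta,y)=(\theta+\sigma,y),\qquad \Delta_\sigma=[0,\sigma)\times M,\qquad H_\sigma(\theta,y)=(\theta/\sigma,y).$$
Following [BGH], a *plugin* of step $\sigma$ is a diffeomorphism $g$ of $V$ such that

* $g=R_\sigma$ on $\Delta_\sigma$;
* the first return time $\mathsf t$ to $\Delta_\sigma$ is bounded;
* $\bigcup_{k\ge0}g^k(\Delta_\sigma)=V$.

Its *output* is the total renormalization $H_\sigma g^{\mathsf t}H_\sigma^{-1}:V\to V$. In [BGH] the step is dyadic. We allow real steps, because in the conservative case the step determines the mean rotation of the output.

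**Theorem B.** *If $M$ is not an interval, then every $G\in\mathcal G(V)$ is the output of volume-preserving plugins arbitrarily $C^\infty$-close to the identity. In particular, this holds on every torus $\mathbb T^d$, $d\ge2$.*

**Theorem C.** *Let $V=\mathbb T\times[0,1]$ with Lebesgue measure. If $g$ is an area-preserving $C^2$ plugin and $\delta=\|g-\mathrm{id}\|_{C^2}$ is small enough, then its output $G$ satisfies*
$$\int_V|y\circ G-y|\le C\delta^2,$$
*with an absolute constant $C$. For any $2\le r\le\infty$, a map $G\in\mathcal G(V)$ is the output of area-preserving plugins arbitrarily $C^r$-close to the identity if and only if it has the form $G(x,y)=(x+\nu(y),y)$.*

One consequence is that $\mathbb T^2$ carries Lebesgue-preserving ergodic diffeomorphisms with nonzero Lyapunov exponents arbitrarily $C^\infty$-close to the identity (§6). In [BGH] the invariant volume form was not prescribed.

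**Scope.** Our target maps are $C^\infty$. We do not prove a version in which $f$ is only $C^r$ and $F$ is $C^r$-close to the identity for the same finite $r$. Theorem C concerns plugins, not arbitrary renormalization domains.

### Method

We approximate the target, with error $O(n^{-p})$, by a product of $O(n^a)$ elementary maps, where **$a$ does not depend on $p$**. We realize this product exactly, at a scale that is polynomial in $1/n$, again with an exponent independent of $p$. For large $p$, the remaining error is so small that it can be inserted directly.

Approximation by shears comes from [T1, BT2], and high-order splitting from Suzuki [S] and Yoshida [Y]. Conjugating a small translation is in the spirit of Anosov and Katok [AK]. Concatenating perturbations along a circle and enlarging iterates of the return domain are ideas used in [BGH].

## 2. A splitting lemma

On a compact manifold, $\|\cdot\|_s$ is the $C^s$ norm and $d_s(f,g)=\|f-g\|_s$. Maps are measured through a fixed Euclidean embedding. Vector fields are tangent to the boundary, $e^X$ is the time-one map of $X$, and products of maps are compositions. After reparametrizing time, we regard time-dependent fields as depending on $t\in\mathbb T$.

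An isotopy $(f_\lambda)_{\lambda\in[0,1]}$, with $f_0=\mathrm{id}$, is regarded as a diffeomorphism of $[0,1]\times V$. Its norms therefore include derivatives in $\lambda$. For a time-dependent field $X_t$, we write $\phi^X_\lambda$ for the time-one map of $\lambda X_t$.

We use four standard consequences of the chain rule and Gronwall's inequality, for $s\ge1$.

* **(E1)** If $\int_0^1\|X_t\|_s\,dt\le A$, then the time-one map $\phi$ satisfies $d_s(\phi^{\pm1},\mathrm{id})\le C(A,s)\int_0^1\|X_t\|_s\,dt$. This includes products $\prod e^{X_i}$ with $\sum\|X_i\|_s\le A$. For fields bounded in $C^{s+1}$, the time-one map is a Lipschitz function of the field in the $C^s$ norms.
* **(E2)** If $Q\ge2$ bounds $\|a\|_{s+1},\|b\|_s,\|f\|_s,\|g\|_s$, then $\|afb\|_s\le Q^{C_s}$ and $d_s(afb,agb)\le Q^{C_s}d_s(f,g)$.
* **(E3)** Suppose all consecutive products $f_j\cdots f_i$ are bounded by $Q$ in $C^{s+1}$, and $\eta=\sum_j d_s(f_j,g_j)$ is small in terms of $Q$ and $s$. Then $d_s(f_m\cdots f_1,g_m\cdots g_1)\le C(Q,s)\eta$. This follows by telescoping and induction on $m$.
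* **(E4)** If an isotopy $P_\lambda$ is at small $d_{s+1}$-distance $\eta$ from a fixed isotopy $f_\lambda$, then the field generating $f_\lambda P_\lambda^{-1}$ is $O(\eta)$ in $C^s$.

**Lemma 1.** *Let $V$ be a compact manifold and $p,s\ge1$. Let $X_t=\sum_{i\in I}X_t^i$ be a finite sum with $\sum_i\|X^i\|_k\le A_k$ for all $k$, the norms being taken on $\mathbb T\times V$. For all large $n$ there are autonomous fields $Y_1,\dots,Y_m$, with $m\le3^pn|I|$, such that*

* *each $Y_j$ has the form $cX^i_t$, with $t$ fixed and $|c|\le C_p/n$;*
* *$\sum_j\|Y_j\|_k\le C_pA_k$ for all $k$;*
* *the isotopies $\phi^X_\lambda$ and $e^{\lambda Y_m}\cdots e^{\lambda Y_1}$ are at $d_s$-distance at most $Cn^{-p}$.*

*The constant $C$ and the threshold for $n$ depend only on $V,p,s,(A_k)$, and not on $|I|$.*

*Proof.* On $[0,1]\times\mathbb T\times V$, with coordinates $(\lambda,t,\xi)$, consider the autonomous field $\hat X=\partial_t+\sum_i\lambda X^i$. Define
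$$S_1(h)=e^{h\partial_t}\prod_i e^{h\lambda X^i},\qquad S_{k+1}(h)=S_k(ah)\,S_k(bh)^{-1}S_k(ah),$$
where $a=(2-2^{1/(k+1)})^{-1}$ and $b=2^{1/(k+1)}a$. Thus $2a-b=1$ and $2a^{k+1}=b^{k+1}$.

We claim that $S_k(h)$ and $e^{h\hat X}$ have the same $k$-jet in $h$ at $h=0$. This is clear for $k=1$. Suppose the Taylor series of the pull-back operator of $S_k(h)$ is $\exp(h\hat X)+h^{k+1}\mathcal D+O(h^{k+2})$. Then that of $S_{k+1}(h)$ is
$$\exp((2a-b)h\hat X)+(2a^{k+1}-b^{k+1})h^{k+1}\mathcal D+O(h^{k+2}),$$
which proves the claim.

In $S_p(h)$ each summand of $\hat X$ occurs $3^{p-1}$ times, with coefficients depending only on $p$. Treat $h\in[0,1]$ as an extra coordinate. Then (E1) bounds $S_p(h)$ and $e^{h\hat X}$ in $C^{s+p+1}$, jointly in all variables and independently of $|I|$. Taylor's formula gives $d_s(S_p(h),e^{h\hat X})\le Ch^{p+1}$. By (E3),
$$d_s\big(S_p(1/n)^n,e^{\hat X}\big)\le Cn^{-p}.$$
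Restrict to $t=0$. The factors $e^{c\partial_t}$ only change the fixed time at which the following fields are evaluated, so the product has the stated form. ∎

## 3. Proof of Theorem A

Write $\xi=(x,y,z)\in\mathbb R\times\mathbb R\times\mathbb R^{d-2}$. In the symplectic case, $x$ and $y$ are conjugate coordinates. Let $B_t$ be the closed ball of radius $t$ about $0$. Let $\mathsf G$ be the group of conservative linear maps. It is connected, and its Lie algebra $\mathfrak g$ is simple.

A *potential* of a field $X$ is a form $\alpha$ with $\iota_X\Omega=d\alpha$. Every form of degree $\deg\Omega-2$ is the potential of a unique conservative field. On a ball, the radial homotopy formula gives every conservative field a potential with $\|\alpha\|_s\le C\|X\|_s$. We cut off fields by cutting off their potentials.

### 3.1. Approximation by elementary maps

**Lemma 2.** *Every conservative embedding $f$ of a ball $B_t$ in $\mathbb R^d$ extends to an element of $\mathcal G(\mathbb R^d)$, generated by compactly supported potentials.*

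*Proof.* The maps $(f(s\xi)-f(0))/s$, together with the connectedness of $\mathsf G\ltimes\mathbb R^d$, give a smooth path $f_s$ of conservative embeddings from the inclusion to $f$. Its velocity field on $f_s(B_t)$ has a potential depending smoothly on $s$. Extend these potentials smoothly to $\mathbb R^d$, with compact support, and integrate. ∎

Let $\mathfrak n$ be the space of those $L\in\mathfrak g$ that have the form
$$L(x,y,z)=(b_0y+\langle b,z\rangle,\ 0,\ y\,b'),\qquad b_0\in\mathbb R,\quad b,b'\in\mathbb R^{d-2}.$$
The *elementary maps* are the shears $S_\psi(x,y,z)=(x,y+\psi(x),z)$ and the maps $e^L$ with $L\in\mathfrak n$ and $\|L\|\le1$. Let $\Sigma\subset\mathsf G$ consist of these maps $e^L$ and of the linear shears with $\psi(x)=tx$, $|t|\le1$.

**Lemma 3.** *Every compact subset of $\mathsf G$ is contained in $\Sigma^k$ for some $k$.*

*Proof.* Decompose $\mathfrak g=\mathfrak n^-\oplus\mathfrak g_0\oplus\mathfrak n$ according to the sign of the eigenvalues of $\mathrm{ad}\,\mathrm{diag}(1,-1,0,\dots,0)$. The group generated by $\Sigma$ contains $SL_2(\mathbb R)\times\{\mathrm{id}\}$. In particular it contains the quarter turn of the $(x,y)$-plane, which conjugates $\mathfrak n$ to $\mathfrak n^-$. So it contains $e^{\mathfrak n}$ and $e^{\mathfrak n^-}$.

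The subalgebra generated by $\mathfrak n$ and $\mathfrak n^-$ is normalized by $\mathfrak g_0$. It is therefore a nonzero ideal, and equals $\mathfrak g$. Hence $\Sigma$ generates $\mathsf G$. As $\Sigma$ is compact, symmetric and contains the identity, Baire's theorem shows that some $\Sigma^k$ has nonempty interior. Finitely many translates of this interior cover any given compact set. ∎

**Proposition 4.** *Given $f$ as in Theorem A and $p,r\ge1$, there are constants $C,\Lambda$ such that, for all large $n$,*
$$f=E\,P_m\cdots P_1\quad\text{on }\mathbb B^d,$$
*where:*

1. *$m\le Cn^{d+1}$, the $P_i$ are elementary, and the shears among them satisfy $|\psi(0)|+\|\psi'\|_{r-1}\le C$;*
2. *$P_i\cdots P_1(\mathbb B^d)\subset B_\Lambda$ for $0\le i\le m$;*
3. *$E\in\mathcal G(B_{3\Lambda})$ and $d_r(E,\mathrm{id})\le Cn^{-p}$.*

*Proof.* Let $X_t$ be the field given by Lemma 2. View it on the torus obtained from a large cube, and expand it in a real Fourier series. The constant term vanishes because $X_t$ has a compactly supported potential.

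The other terms have the form $a(t)\cos\langle k,\xi\rangle$ or $a(t)\sin\langle k,\xi\rangle$. Each is conservative, since conservativity is a homogeneous first-order linear equation with constant coefficients. Thus $a(t)\perp k$. In the symplectic case, $a(t)$ is a multiple of $\mathsf Jk$, where $\mathsf J$ is the standard complex structure.

Keep the $O(n^d)$ terms with $|k|\le n$. For every $s$, the sum of their $C^s$ norms is bounded independently of $n$, and the discarded tail is $O(n^{-p})$ in $C^s$. By Lemma 1 and (E1), there is a product $P_\lambda=\prod e^{\lambda Y_j}$ with $O(n^{d+1})$ factors at $d_{r+2}$-distance $O(n^{-p})$ from $\phi^X_\lambda$. By (E4), the conservative field generating $E_\lambda=\phi^X_\lambda P_\lambda^{-1}$ is $O(n^{-p})$ in $C^{r+1}$. Lift all these isotopies to $\mathbb R^d$.

Each $e^{Y_j}$ equals $AS_\psi A^{-1}$, with $\|\psi\|_r\le C$ and $A\in\mathsf G\cap O(d)$. Indeed, choose $A$ sending the first basis vector to $k/|k|$ and the second to a vector parallel to $a(t)$. By Lemma 3, write $A^{\pm1}$ as products of boundedly many elements of $\Sigma$. This gives (1).

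Since $\sum\|Y_j\|_0\le C$, the partial products of the $e^{Y_j}$ move points a bounded distance. Within a block $AS_\psi A^{-1}$ there are only boundedly many factors. This gives (2).

Finally, multiply a potential of the field generating $E_\lambda$ by a cutoff that equals $1$ on $B_{2\Lambda}$ and is supported in the interior of $B_{3\Lambda}$. For large $n$, the resulting time-one map $E$ agrees with $E_1$ on $B_\Lambda$, and it satisfies (3). ∎

### 3.2. Exact realization

Fix $r$, and set
$$\ell=n^{-d-2},\qquad \tau=\ell^{\,r+2},\qquad \rho=\tau^{\,r+2},\qquad p=r(d+2)(r+2)^2.$$
Thus $n^{-p}=\rho^r$. Apply Proposition 4 with this $p$. From now on $n$ is large, and constants do not depend on $n$.

Conjugate the factorization by the homothety of ratio $1/(10\Lambda)$. Now $f$ is defined on $B^*=B_{1/(10\Lambda)}$, all partial images of $B^*$ lie in $B_{1/10}$, and $E$ is supported in $B_{3/10}$.

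We first construct $F$ on the cylinder
$$\mathcal C=\{(u,v,w)\in\mathbb T\times\mathbb R\times\mathbb R^{d-2}:\ |v|,|w|\le1\}.$$
Its *core* is $\{|v|,|w|\le\frac12\}$. Fix a cutoff $\chi(v,w)$ equal to $1$ near the core and to $0$ near $\partial\mathcal C$. For a function $h(u,v)$, let $X_h$ be the field with potential $\chi h$ in the symplectic case, or $\chi h\,dw_1\wedge\dots\wedge dw_{d-2}$ in the volume case. On the core,
$$X_h=\partial_vh\,\partial_u-\partial_uh\,\partial_v.$$

**Step 1: a periodic tube with variable speed.** For $0\le i\le m+1$, let $J_i\subset\mathbb T$ be the interval of length $\ell$ centred at $2i\ell$. These intervals are disjoint because $m\ell\to0$.

Using bump functions at scale $\ell$, choose $a:\mathbb T\to[\rho^2,\tau]$ with $\|a\|_{r+1}\le C\tau\ell^{-r-1}=C\ell$ and
$$a=\rho\ \text{ on }J_0,\qquad a=\tau\ \text{ on }J_i\text{ if }P_i=S_\psi,\qquad a=\rho^2\ \text{ on }J_i\text{ if }P_i=e^L.$$
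As the constant value of $a$ on $J_{m+1}$ varies from $\rho^2$ to $2\rho^2$, the number $N=\int_{\mathbb T}du/a$ varies continuously by at least $\ell/(2\rho^2)>1$. We may therefore assume that $N$ is an integer.

Let $\gamma'=a(\gamma)$ and $\gamma(0)=0$. The map
$$\Phi(x,y,z)=\Big(\gamma(x),\ \frac{\rho^2y}{a(\gamma(x))},\ \rho z\Big)$$
embeds $(\mathbb R/N\mathbb Z)\times\{|y|,|z|\le\frac12\}$ in the core and multiplies $\Omega$ by a constant. It sends $\partial_x$ to $a\,\partial_u-a'v\,\partial_v=X_{av}$.

Put $T=e^{X_{av}}$ and $\Phi_k(x,y,z)=\Phi(x+k,y,z)$ on $B_{1/2}$. Then
$$d_r(T,\mathrm{id})\le C\ell,\qquad T\Phi_k=\Phi_{k+1},\qquad \Phi_0(\xi)=\Phi_N(\xi)=\rho\xi .$$
We shall take
$$F=D_0D_1\cdots D_m\,T,$$
where $D_i\in\mathcal G(\mathcal C)$ is supported over $J_i$ and $d_r(D_i,\mathrm{id})\le C\ell$. As the supports are disjoint, this gives $d_r(F,\mathrm{id})\le C\ell$.

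**Step 2: the case $P_i=S_\psi$.** Choose an integer $k_i\in(0,N)$ such that $u_i=\gamma(k_i)$ is within $\tau$ of $2i\ell$. Then
$$\Phi_{k_i}(x,y,z)=(u_i+\tau x,\ \rho^2y/\tau,\ \rho z).$$
Choose $\Psi\in C_c^\infty(-\frac12,\frac12)$ with $\Psi'=\psi$ on $[-\frac1{10},\frac1{10}]$ and $\|\Psi\|_{r+1}\le C$. Set
$$h(u,v)=-\rho^2\,\Psi\big((u-u_i)/\tau\big),\qquad D_i=e^{X_h}.$$
Then $d_r(D_i,\mathrm{id})\le C\rho^2\tau^{-r-1}\le C\ell$. In the chart $\Phi_{k_i}$, the field $X_h$ is $\Psi'(x)\partial_y$. Hence
$$D_i\Phi_{k_i}(\xi)=\Phi_{k_i}(P_i\xi)\qquad\text{whenever }\xi,P_i\xi\in B_{1/10}.\tag{1}$$
Moreover, $D_i$ is the identity on $\Phi_k(B_{1/10})$ for $k\not\equiv k_i \pmod N$.

**Step 3: the case $P_i=e^L$.** Over $J_i$ we have $\Phi_k(x,y,z)=(\gamma(k)+\rho^2x,y,\rho z)$. On the core over $J_i$, away from its endpoints, $T$ is the translation $R:u\mapsto u+\rho^2$.

In these coordinates $L$ becomes the conservative field
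$$\hat L(u,v,w)=\big(\rho^2b_0v+\rho\langle b,w\rangle,\ 0,\ \rho v\,b'\big).$$
It has a potential $\alpha$ whose coefficients are quadratic polynomials in $(v,w)$ of size $O(\rho)$, independent of $u$. In the symplectic case this holds because the $v$-component of $\hat L$ vanishes. In the volume case, write $\zeta=(u,v,w)$. Then $\hat L$ is a combination of fields $\zeta_j\partial_{\zeta_k}$ with $j\ne k$ and $\zeta_j\neq u$, and such a field has potential $\pm\frac12\zeta_j^2\bigwedge_{l\ne j,k}d\zeta_l$.

Work with $u\in\mathbb R$. Let $\beta(u)$ equal $0$ for $u\le2i\ell-\ell/8$ and $1$ for $u\ge2i\ell+\ell/8$, with $\|\beta\|_{r+1}\le C\ell^{-r-1}$. Let $K$ be the time-one map of the field with potential $\beta\chi\alpha$. Then
$$d_r(K^{\pm1},\mathrm{id})\le C\rho\,\ell^{-r-1}=o(\ell).$$
Set $D_i=KRK^{-1}R^{-1}$, so that $d_r(D_i,\mathrm{id})\le C\ell$.

Where $\beta$ is constant, the field generating $K$ is invariant under translations in $u$. Thus $D_i$ is the identity for $|u-2i\ell|\ge\ell/4$. It defines an element of $\mathcal G(\mathcal C)$, an isotopy being obtained by replacing $K$ with the time-$t$ maps.

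Choose integers $0<k^-<k^+<N$ with $\gamma(k^\pm)$ within $\rho^2$ of $2i\ell\pm\ell/3$. Suppose $\xi,P_i\xi\in B_{1/10}$. For $k^-\le k\le k^+$, the points $K\Phi_k(\xi)$ lie in the core over $J_i$, away from its endpoints. There $F=D_iR=KRK^{-1}$. Also, $K$ fixes $\Phi_{k^-}(\xi)$ and agrees with $e^{\hat L}$ at $\Phi_{k^+}(\xi)$. Therefore
$$F^{k^+-k^-}\Phi_{k^-}(\xi)=K\Phi_{k^+}(\xi)=\Phi_{k^+}(P_i\xi).\tag{2}$$
For the other indices $k\in[0,N]$, the map $D_i$ is the identity on $\Phi_k(B_{1/10})$.

**Step 4: the error term.** Define $D_0(\rho\xi)=\rho E(\xi)$ on $\Phi_0(B_{3/10})$, and extend it by the identity. Then
$$d_r(D_0,\mathrm{id})\le C\rho^{1-r}n^{-p}=C\rho.$$
Its support misses $\Phi_k(B_{1/10})$ for $0<k<N$.

Follow the orbit of $\rho\xi$, for $\xi\in B^*$. It passes over $J_1,\dots,J_m$ in order. By (1) and (2), the maps $P_1,\dots,P_m$ are applied in turn to its coordinate $\xi$. At time $N$ it meets $D_0$. Hence
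$$F^N(\rho\xi)=\rho\,EP_m\cdots P_1(\xi)=\rho f(\xi).$$
At each time $0<k<N$, the orbit lies in $\Phi_k(B_{1/10})$ or over some $J_i$ with $i\ge1$. In particular it lies outside $\rho B^*$. So the sets $F^k(\rho B^*)$, $0\le k<N$, are pairwise disjoint.

**Step 5: passage to the ball.** Polar coordinates give an area- and orientation-preserving embedding $j:\mathbb T\times[-1,1]\to\mathbb R^2$. By Lemma 2, its restriction to a small disc about $(0,0)$ extends to some $\hat\jmath\in\mathcal G(\mathbb R^2)$. Replacing $j$ by $\hat\jmath^{-1}j$, we have $j(u,v)=(u,v)$ near $(0,0)$.

For a fixed small $\epsilon$, the map $\epsilon\,(j\times\mathrm{id})$ embeds $\mathcal C$ in the interior of $\mathbb B^d$. It multiplies $\Omega$ by a constant and is a homothety near $0$. Transport $F$ by this map and extend it by the identity. The result is $C\ell$-close to the identity in $C^r$. It satisfies (2) and (3) of Theorem A with
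$$\varrho=\frac{\epsilon}{10\Lambda}\,\ell^{(r+2)^2}.$$
Take the least admissible $n$ with $C\ell\le\delta$. Then $\ell\ge c'\delta$ for a constant $c'>0$, and Theorem A follows. ∎

## 4. Proof of Theorem B

We write $(x,y)\in\mathbb T\times M$ for the coordinates of the output, and $(\theta,y)$ for those of the plugin.

Call a field $Y=\nu\,\partial_x+W$ on $V$, with $W$ tangent to $M$, *balanced* if it is divergence-free and $\int_V\nu=0$. By the divergence theorem, $\int_M\nu(x,\cdot)\,d\mu=0$ then holds for every $x$.

Balanced fields are preserved by any volume-preserving map $\phi$ isotopic to the identity, since $\phi^*dx-dx$ is exact. Hence isotopies generated by balanced fields form a group, invariant under conjugation by such maps.

Let $G_t$ be a compactly supported volume-preserving isotopy ending at $G$. Let $\alpha_t$ be its mean displacement in $x$. Then $R_{-\alpha_t}G_t$ is generated by a balanced field. Thus
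$$G=R_\alpha G',$$
where $G'$ is the time-one map of a balanced field $X_t$. The $M$-component of $X_t$ is supported over a compact set $M_0\subset\operatorname{int}M$.

We use two kinds of balanced fields.

* A *horizontal field* is a divergence-free field $W(y)$ on $M$.
* A *twist field of slope $\kappa$* is a field
$$Y(x,y)=\nu(e^{\kappa xZ}y)\,(\partial_x-\kappa Z).$$
Here $Z$ is divergence-free on $M$, the function $\nu\in C^\infty(M)$ has zero mean, and $\nu\circ e^{\kappa Z}=\nu$.

### 4.1. Approximation

**Proposition 5.** *Suppose $M$ is not an interval. Fix $p,r\ge1$ and put $q=n^{6r+7}$. For all large $n$,*
$$G'=E\,e^{Y_m}\cdots e^{Y_1},\qquad m\le Cn^4,$$
*where $E$ is the time-one map of a time-dependent balanced field of $C^{r+1}$ norm at most $Cn^{-p}$. Each $Y_i$ is either horizontal with $\|W\|_r\le C$, or a twist field with*
$$|\kappa|\le2/q,\qquad \|\nu\|_{r+1}\le C(nq)^{r+2},$$
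*and with $Z$ in a finite family independent of $n$.*

*Proof.* **Step 1: charts.** An *annular chart* is an embedding of
$$\mathbb T\times\{z\in\mathbb R^{\dim M-1}:|z|\le1\}$$
in $\operatorname{int}M$, with coordinates $(u,z)$, such that $\partial_u$ preserves $\mu$. Attach to it the set $O=\{|u|<\frac14,\ |z|<\frac12\}$ and the divergence-free field $Z=\chi(z)\partial_u$. Here $\chi=1$ for $|z|\le\frac12$ and $\chi=0$ near $|z|=1$.

Every interior point lies in some $O$ with $Z$ tangent there to any prescribed line. If $\dim M\ge2$, take local coordinates in which $\mu$ is Lebesgue measure, and a thin rotationally symmetric tube around a small circle through the point. If $M$ is a circle, take $\mu$-arc length. This is the only use of the hypothesis on $M$.

Using dual bases and a partition of unity, we obtain finitely many charts and $1$-forms $\omega_j$, compactly supported in $O_j$, such that $W=\sum_j\omega_j(W)Z_j$ for all vectors $W$ based in $M_0$.

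For a function $h$ on $V$ put
$$X^j_h=(Z_jh)\,\partial_x-(\partial_xh)\,Z_j.$$
This field is balanced. Let $W_t(x,y)$ be the $M$-component of $X_t$, and let $\bar W_t(y)$ be its average over $x$. Averaging $\operatorname{div}X_t=0$ shows that $\bar W_t$ is divergence-free. The functions
$$h_{j,t}(x,y)=-\int_0^x\omega_j\big(W_t(x',y)-\bar W_t(y)\big)\,dx'$$
are periodic in $x$ and compactly supported in $\mathbb T\times O_j$.

The field $X_t-\bar W_t-\sum_jX^j_{h_{j,t}}$ is balanced and has no $M$-component. It therefore equals $\nu_t(y)\partial_x$, with $\nu_t$ of zero mean. So
$$X_t=\bar W_t+\nu_t\,\partial_x+\sum_jX^j_{h_{j,t}}.\tag{3}$$

**Step 2: first splitting.** Let $p'$ be a large integer, to be chosen below. Apply Lemma 1 to (3). It approximates $\phi^X_\lambda$, within $Cn^{-p'}$ in $C^{r+2}$, by a product of $O(n)$ isotopies $e^{\lambda Y}$. By (E1), its consecutive subproducts are bounded in every $C^s$.

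The horizontal factors and the twists of slope $0$ already have the required form. It remains to replace each factor with $Y=X^j_h$. Here $h$ ranges over a bounded subset of $C^\infty$ and is compactly supported in $\mathbb T\times O_j$.

**Step 3: second splitting.** In the $j$-th chart, expand $h$ in a Fourier series in $(x,u)\in\mathbb T^2$. Keep the frequencies $|k|,|l|\le n$. Lemma 1 and (E1) give an isotopy $Q_\lambda$ within $Cn^{-p'}$ of $e^{\lambda Y}$ in $C^{r+2}$. It is a product of $O(n^3)$ flows of fields $X^j_{h'}$, where
$$h'=\operatorname{Re}\big(c(z)e^{2\pi i(kx+lu)}\big).$$
The functions $c$ are bounded in $C^\infty$ and supported in $|z|<\frac12$.

To make the slopes small, use the Dehn twist $T_q(x,u,z)=(x-qu,u,z)$, defined over the chart. It preserves $dx\wedge du$, so it sends $X^j_{h'}$ to the analogous field with $l$ replaced by $l'=l+kq$. If $k=l=0$, the field is zero. Otherwise $l'\ne0$, and the new field is the twist field with
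$$\kappa=k/l',\qquad Z=Z_j,\qquad \nu=l'\operatorname{Re}\big(2\pi i\,c(z)e^{2\pi il'u}\big).$$
Since $|l|\le n\le q/2$, we have $|\kappa|\le2/q$. Also $\|\nu\|_{r+1}\le C(nq)^{r+2}$.

Choose a function $\varphi\in C^\infty(M)$ of zero mean that equals $u$ on $O_j$. Put $T=e^{-q\varphi\partial_x}$, the time-one map of a twist field of slope $0$. Then
$$Q'_\lambda=T^{-1}\,(T_qQ_\lambda T_q^{-1})\,T$$
is generated by a balanced field, and $Q'_1$ is a product of $O(n^3)$ factors of the required form.

We have $T=T_q$ on $\mathbb T\times O_j$, which contains the support of $Y$. So the same two conjugations leave $e^{\lambda Y}$ unchanged. By (E2),
$$d_{r+2}(Q'_\lambda,e^{\lambda Y})\le Cq^{C_r}n^{-p'},$$
where the exponent $C_r$ does not depend on $p'$.

**Step 4: conclusion.** Make all these replacements. By (E3), the resulting isotopy $P_\lambda$ is within $Cn\,q^{C_r}n^{-p'}$ of $\phi_\lambda^X$ in $C^{r+2}$. Choose $p'$ so that this is $O(n^{-p})$. The isotopy $\phi^X_\lambda P_\lambda^{-1}$ is generated by a balanced field, which is $O(n^{-p})$ in $C^{r+1}$ by (E4). Let $E$ be its endpoint. ∎

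### 4.2. Construction of the plugin

Fix $r$, and put
$$\ell=n^{-6},\qquad A=(6r+8)(r+3),\qquad p=rA+1.$$
Apply Proposition 5 with this $p$. Choose $\sigma\in[\frac12n^{-A},n^{-A}]$ with $-1/\sigma\equiv\alpha\pmod1$. Then
$$\ell^{-r-1}/q,\qquad \sigma\ell^{-r-1}(nq)^{r+2},\qquad \sigma^{-r}n^{-p}\qquad\text{are all }O(1/n).\tag{4}$$

Lift all flows to $\mathbb R\times M$. For a lifted map $P$, the map $P^\sigma=H_\sigma^{-1}PH_\sigma$ commutes with $R_\sigma$. Let $P_i=e^{Y_i}$ for $i\le m$, and $P_{m+1}=E$. Let
$$J_i=[\tfrac14+2i\ell,\ \tfrac14+(2i+1)\ell].$$

**Lemma 6.** *For each $i$ there is a volume-preserving diffeomorphism $\Psi_i$ of $\mathbb R\times M$ such that, uniformly in $i$:*

* *$\Psi_i=\mathrm{id}$ to the left of $J_i\times M$, and $\Psi_i=P_i^\sigma$ to its right;*
* *$\Psi_i$ changes $\theta$ by $o(\ell)$;*
* *$d_r(\Psi_iR_\sigma\Psi_i^{-1},\mathrm{id})=O(1/n)$.*

*Proof.* Let $\beta(\theta)$ pass from $0$ to $1$ within the middle third of $J_i$, with $\|\beta\|_k\le C_k\ell^{-k}$.

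Fix a Riemannian metric on $M$ with volume $\mu$. For $\nu$ of zero mean, let $\mathcal U\nu$ be the gradient of a solution of the Poisson equation with right side $\nu$ and Neumann boundary conditions. This field is tangent to $\partial M$, is linear in $\nu$, and has divergence $\nu$. Schauder estimates give $\|\mathcal U\nu\|_k\le C_k\|\nu\|_{k+1}$.

*Horizontal fields.* Take $\Psi_i(\theta,y)=(\theta,e^{\beta(\theta)W}y)$. Then
$$\Psi_iR_\sigma\Psi_i^{-1}(\theta,y)=\big(\theta+\sigma,\ e^{(\beta(\theta+\sigma)-\beta(\theta))W}y\big).$$
This is $O(\sigma\ell^{-r-1})$-close to the identity in $C^r$.

*The error $E$.* Let $\nu_t\partial_x+W_t$ be its generating field, and put $U_t(x,\cdot)=\mathcal U(\nu_t(x,\cdot))$. Let $\Psi_{m+1}$ be the time-one map of
$$\beta(\theta)\big(\sigma\nu_t\,\partial_\theta+W_t\big)-\sigma\beta'(\theta)\,U_t,$$
where $\nu_t,W_t,U_t$ are evaluated at $(\theta/\sigma,y)$. The divergence of this field is $\sigma\beta'\nu_t-\sigma\beta'\nu_t=0$. Its $\theta$-component is $O(\sigma)$. Since $\sigma\le\ell$, its $C^r$ norm is $O(\sigma^{-r}n^{-p})$. The conclusions follow from (E1) and (4).

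*Twist fields.* For a function $b$ on $\mathbb R$, define the volume-preserving map
$$\Gamma_b(\theta,y)=(\theta,\ e^{\kappa b(\theta)Z/\sigma}y).$$
It satisfies
$$\Gamma_bR_\sigma\Gamma_b^{-1}(\theta,y)=\Big(\theta+\sigma,\ e^{\kappa\frac{b(\theta+\sigma)-b(\theta)}{\sigma}Z}y\Big).\tag{5}$$
Write $\Gamma$ for the map with $b(\theta)=\theta$, and put
$$S=\Gamma R_\sigma\Gamma^{-1}:(\theta,y)\mapsto(\theta+\sigma,e^{\kappa Z}y).$$
The map $\Gamma H_\sigma^{-1}(x,y)=(\sigma x,e^{\kappa xZ}y)$ sends $Y_i$ to $\sigma\nu(y)\partial_\theta$. The latter field is invariant under $S$.

Let $K$ be the time-one map of the divergence-free field $\sigma(\beta\nu\,\partial_\theta-\beta'\,\mathcal U\nu)$. By (4), it is $O(1/n)$-close to the identity in $C^r$, and it changes $\theta$ by at most $\sigma\|\nu\|_0=o(\ell)$. Where $\beta$ is constant, the field is invariant under $S$. So $KSK^{-1}S^{-1}$ is supported over the middle half of $J_i$.

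Choose $b$ supported in the middle three quarters of $J_i$, equal to $\theta$ on the middle half, with $\|b\|_{r+1}\le C\ell^{-r-1}$. Set
$$\Psi_i=\Gamma_b\Gamma^{-1}K\Gamma.$$
The first two conclusions hold by construction. The map $\Gamma_b\Gamma^{-1}$ is the identity over the middle half of $J_i$, so it commutes with $KSK^{-1}S^{-1}$. Hence
$$\Psi_iR_\sigma\Psi_i^{-1}=(KSK^{-1}S^{-1})\,(\Gamma_bR_\sigma\Gamma_b^{-1}).$$
The maps $K^{\pm1}$ and $S^{\pm1}$ are $O(1/n)$-close to the identity in $C^r$. By (5), the last factor is at distance $O(\sigma+|\kappa|\ell^{-r-1})=O(1/n)$ from it. ∎

Put $D_i=\Psi_iR_\sigma\Psi_i^{-1}R_\sigma^{-1}$. Since $P_i^\sigma$ commutes with $R_\sigma$, the map $D_i$ is supported over an $o(\ell)$-neighbourhood of $J_i$. These supports are disjoint and lie over $[\frac14,\frac12]$. For $j>i$, the map $\Psi_j$ is the identity on the support of $D_i$, so it commutes with $D_i$. Therefore $\Psi=\Psi_{m+1}\cdots\Psi_1$ satisfies
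$$\tilde g:=\Psi R_\sigma\Psi^{-1}=D_1\cdots D_{m+1}R_\sigma .$$
Regard the $D_i$ as maps of $V$. The right side then defines a volume-preserving diffeomorphism $g$ of $V$. It equals $R_\sigma$ on $\Delta_\sigma$, and $d_r(g,\mathrm{id})=O(1/n)$.

The partial products of $\Psi$ change $\theta$ by $o(1)$. Hence $\Psi=\mathrm{id}$ on $\{\theta\le\frac14\}$ and $\Psi=\tilde G^\sigma$ on $\{\theta\ge\frac12\}$, where $\tilde G$ is a lift of $G'$.

The sets $\tilde g^k(\Delta_\sigma)=\Psi R_\sigma^k(\Delta_\sigma)$, $k\ge0$, partition $\{\theta\ge0\}$, and $\{\theta\ge1\}$ is forward invariant under $\tilde g$. So the $g$-iterates of $\Delta_\sigma$ cover $V$.

A point $\zeta\in\Delta_\sigma$ first returns to $\Delta_\sigma$ when its $\tilde g$-orbit enters $[1,1+\sigma)\times M$. This happens at a time $k\le2/\sigma$, at the point $R_\sigma^k\tilde G^\sigma\zeta$. Thus $g$ is a plugin. Subtracting $1$ from $\theta$ and applying $H_\sigma$, we find that its output is
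$$R_{k-1/\sigma}\,G'=R_\alpha G'=G .$$
Since $r$ is arbitrary and $n$ can be arbitrarily large, Theorem B follows. ∎

## 5. Proof of Theorem C

We use Poincaré's midpoint generating function, which is an almost conserved quantity.

For small $\delta$, the midpoint map $\pi=\frac12(\mathrm{id}+g)$ is a diffeomorphism of the annulus preserving each boundary circle. Put $X=(g-\mathrm{id})\circ\pi^{-1}$. This field is tangent to the boundary, satisfies $\|X\|_2\le C\delta$, and
$$g=(\mathrm{id}+\tfrac12X)\circ(\mathrm{id}-\tfrac12X)^{-1}.$$
Area preservation gives $\det(I+\frac12DX)=\det(I-\frac12DX)$, that is, $\operatorname{div}X=0$. Tangency to the boundary then gives a single-valued $C^3$ function $h$ with
$$X=(\partial_yh,-\partial_\theta h),\qquad h|_{y=0}=0,\qquad \|h\|_3\le C\delta.$$

On the strip $\pi(\Delta_\sigma)=[\sigma/2,3\sigma/2)\times[0,1]$ we have $X=(\sigma,0)$, so $h=\sigma y$ there. In particular, $h=\sigma$ on the circle $y=1$.

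Every orbit meets $\Delta_\sigma$, so $g$ has no fixed point. Thus $h$ has no critical point and takes its extrema on the boundary. Hence $0\le h\le\sigma$. The interpolation inequality now gives
$$\|X\|_0\le C\|h\|_0^{2/3}\|h\|_3^{1/3}\le C\sigma^{2/3}\delta^{1/3}.$$

Expand $h(\zeta+\frac12X(\zeta))-h(\zeta-\frac12X(\zeta))$ by Taylor's formula at $\zeta$. The terms of orders zero and two cancel, and $dh(X)=0$. Therefore
$$\eta:=\|h\circ g-h\|_0\le C\|h\|_3\|X\|_0^3\le C\delta^2\sigma^2.$$

For $\zeta\in\Delta_\sigma$, the points $\zeta$ and $g\zeta$ have the same $y$-coordinate, and one of them lies in $\pi(\Delta_\sigma)$. So $|h-\sigma y|\le\eta$ on $\Delta_\sigma$. It follows that
$$\sigma\,|y\circ g^{\mathsf t}-y|\le(\mathsf t+2)\,\eta\quad\text{on }\Delta_\sigma.$$
By Kac's formula, the mean of $\mathsf t$ over $\Delta_\sigma$ is $1/\sigma$. Averaging gives
$$\int_V|y\circ G-y|\le\frac\eta\sigma\Big(\frac1\sigma+2\Big)\le C\delta^2 .$$

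If $G$ is the output of such plugins with $\delta\to0$, then $y\circ G=y$. Preservation of area and orientation forces $G(x,y)=(x+\nu(y),y)$.

Conversely, such a map equals $R_\alpha e^{(\nu-\alpha)\partial_x}$ with $\alpha=\int\nu$. Apply §4.2 with this single twist field of slope $0$ and with $E=\mathrm{id}$. That construction uses the hypothesis on $M$ only through Proposition 5, which is not needed here. ∎

## 6. Consequences

**Corollary D.** *Let $(f_j)$ be any sequence of conservative embeddings $\mathbb B^d\to\mathbb R^d$. Arbitrarily $C^\infty$-close to the identity there is a single conservative diffeomorphism of $\mathbb B^d$ having every $f_j$ as an exact renormalized iterate.*

*Proof.* Choose disjoint balls converging to an interior point. In the $j$-th ball, realize $f_j$ by Theorem A with a map that is $2^{-j}\delta$-close to the identity in $C^{r+j}$. These maps glue to a smooth diffeomorphism that is $\delta$-close to the identity in $C^r$. ∎

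**Corollary E.** *Any smooth area-preserving surface diffeomorphism with an elliptic periodic point is a $C^\infty$-limit of area-preserving maps having a periodic disc whose return map is smoothly conjugate to any prescribed conservative diffeomorphism of $\mathbb B^2$.*

*Proof.* An arbitrarily $C^\infty$-small area-preserving perturbation creates a periodic disc whose return map is the identity. See [GT]; this fact is also recalled in [FS], where it is attributed to Katok. Compose with the map given by Theorem A, placed in a Darboux chart inside this disc. ∎

This raises the regularity of the corollary in [FS] from $C^{2+\varepsilon}$ to $C^\infty$.

**Corollary F.** *Every $C^\infty$-neighbourhood of the identity of $\mathbb T^2$ contains a diffeomorphism that preserves Lebesgue measure, is ergodic for it, and has nonzero Lyapunov exponents almost everywhere.*

*Proof.* Katok [K] constructs a smooth area-preserving Bernoulli map of the disc with nonzero exponents, arbitrarily flat to the identity at the boundary, and transplants it to every compact surface. On $\mathbb T^2$, the resulting map $G$ is the identity outside an open topological disc of full measure. So $G$ is isotopic to the identity, and by Moser's theorem [Mo] it lies in $\mathcal G(\mathbb T^2)$.

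By Theorem B, $G$ is the output of an area-preserving plugin $g$ in the given neighbourhood. The map $g$ is a tower over $G$ with bounded height, of mean $1/\sigma$. Hence $g$ is ergodic, and its exponents are $\sigma$ times those of $G$. ∎

Likewise, Theorem A applied to Katok's disc map gives a new proof of Herman's positive entropy conjecture, first proved in [BT1].
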